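\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[all]{xy}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}

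\begin{document}

\title{Sarkisov program for Koll\'ar components and limits of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the graph of Koll\'ar components of a klt singularity is connected, and that any two klt limits of a family of Fano varieties are joined by a finite chain of special degenerations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
All varieties are defined over $\mathbb C$.

Many questions on klt singularities are studied by turning them into questions on Fano varieties. Let $z\in(X,\Delta)$ be a klt singularity. Then there is a projective birational morphism $Y\to X$, an isomorphism away from $z$, whose fiber over $z$ is a prime divisor $E$, such that $(Y,\Delta_Y+E)$ is plt and $-(K_Y+\Delta_Y+E)$ is ample$/X$ (cf. \cite{Pro00}, \cite{Kud01}, \cite{Xu14}). The divisor $E$ is a log Fano variety, called a \emph{Koll\'ar component}.

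A singularity usually has many Koll\'ar components. At a smooth point, for instance, every weighted blow-up in every system of coordinates gives one. Xu and Zhuang \cite{XZ25} introduced \emph{Koll\'ar models}, for which $E$ may be reducible and $(Y,\Delta_Y+E)$ is qdlt. Each component of $E$ is then a Koll\'ar component. A Koll\'ar model with two components therefore relates two Koll\'ar components, much as a Sarkisov link relates two Mori fiber spaces (cf. \cite{Cor95}, \cite{HM13}). We call such a model a \emph{link}. The \emph{graph of Koll\'ar components} has the Koll\'ar components as vertices and the links as edges.

\begin{ques}[cf. the questions at the end of \cite{Zhu23}]\label{ques: graph}
Is the graph of Koll\'ar components of a klt singularity connected?
\end{ques}

The closest earlier result is due to Y.~Liu and Xu. It concerns \emph{Koll\'ar valuations}, i.e. the lc places of Koll\'ar models.

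\begin{thm}[{\cite[Theorem 1.7]{LX24}}]\label{thm: liu xu}
Let $z\in(X,\Delta)$ be a klt singularity and $D$ a $\Qq$-complement such that $(X,\Delta+D)$ is klt away from $z$. Then the Koll\'ar valuations in the dual complex of $(X,\Delta+D)$ form a path connected set.
\end{thm}

This compares valuations that are lc places of one complement. The path is traced by minimizers of normalized volumes, and the theorem does not provide a finite sequence of links.

There is a global version of the problem. A family of Fano varieties over a punctured curve may have many klt Fano limits. Blum and Xu \cite{BX19} proved that two K-semistable limits have a common special degeneration. By \cite{ABB+23}, two limits that carry a common complement have a common degeneration, which in general is only slc. One would like to compare arbitrary klt limits without leaving the class of klt Fano varieties.

We treat the two situations together. A \emph{Fano germ} is a contraction $X\to Z$ onto a normal affine variety of positive dimension, a closed point $z\in Z$, and a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample$/Z$. Singularities are the case $X=Z$, and degenerations are the case $\dim Z=1$. Koll\'ar models of a Fano germ are defined in Section 2. Our main theorem answers Question \ref{ques: graph}.

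\begin{thm}\label{thm: main}
Assume that
\begin{itemize}
\item $(X,\Delta)\to Z\ni z$ is a Fano germ, and
\item $E$ and $E'$ are two of its Koll\'ar components.
\end{itemize}
Then
\begin{enumerate}
\item there are Koll\'ar components $E=G_0,G_1,\dots,G_m=E'$ such that, for each $k\geq 1$, $G_{k-1}$ and $G_k$ are the two components of a dlt link, and
\item if $X=Z$ has dimension $n\geq 2$, the sequence can be chosen so that for each $k$ there is $\lambda_k\in[0,1]$ with
$$v_{G_k}\geq\lambda_kv_E\quad\text{and}\quad v_{G_k}\geq(1-\lambda_k)v_{E'}\quad\text{on }\Oo_{X,z},$$
where $v_G:=\ord_G/A_{X,\Delta}(G)$. In particular, the normalized volumes satisfy
$$\hvol(G_k)^{1/n}\leq\hvol(E)^{1/n}+\hvol(E')^{1/n}.$$
\end{enumerate}
\end{thm}
\begin{center}$\xymatrix@C=1.2em{
 & Y_{G_0,G_1}\ar@{-->}[dl]\ar@{-->}[dr] & & \cdots\ar@{-->}[dl]\ar@{-->}[dr] & & Y_{G_{m-1},G_m}\ar@{-->}[dl]\ar@{-->}[dr] & \\
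Y_{G_0} & & Y_{G_1} & & Y_{G_{m-1}} & & Y_{G_m}}$
\end{center}

Connectedness is the first case of a stronger statement. The lc places of a Koll\'ar model $Y$ with $r$ components form, up to scaling, a simplex $\Sigma(Y)$ of dimension $r-1$ in the space of valuations.

\begin{thm}\label{thm: contractible}
Any finite collection $Y_1,\dots,Y_k$ of Koll\'ar models of a Fano germ can be enlarged to a finite collection $Y_1,\dots,Y_l$ of Koll\'ar models such that $\Sigma(Y_1)\cup\dots\cup\Sigma(Y_l)$ is contractible.
\end{thm}

So the set of all Koll\'ar valuations, with no complement fixed, is path connected and is a directed union of compact contractible polyhedra. We do not claim that it is contractible for the topology of pointwise convergence.

For degenerations we obtain the following. No stability condition and no common complement is assumed.

\begin{thm}\label{thm: limits}
Assume that
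\begin{itemize}
\item $z\in Z$ is a point of a smooth affine curve,
\item $(X,\Delta)\to Z$ and $(X',\Delta')\to Z$ are Fano germs that are isomorphic over $Z\setminus\{z\}$, and
\item the scheme-theoretic fibers $(X_z,\Delta_z)$ and $(X'_z,\Delta'_z)$ are klt.
\end{itemize}
Then there are klt log Fano pairs
$$(X_z,\Delta_z)=(V_0,\Delta_0),\ (V_1,\Delta_1),\ \dots,\ (V_m,\Delta_m)=(X'_z,\Delta'_z)$$
such that
\begin{enumerate}
\item each $(V_k,\Delta_k)$ is a limit of the given family after a finite base change, and
\item $(V_{k-1},\Delta_{k-1})$ and $(V_k,\Delta_k)$ have a common special degeneration for each $k\geq 1$.
\end{enumerate}
\end{thm}

The proofs do not use K-stability. On a single log resolution $W$ we consider the convex set of divisors $B$, with negative coefficients allowed, such that $-(K_W+B)$ is ample. The faces of the polyhedron of sub-lc divisors that meet this set give Koll\'ar models, by a variant of the MMP argument of \cite{Xu14} and \cite{XZ25}. Convexity shows that these faces form a contractible complex. Reading links off a path in a space of divisors is a technique of \cite{HM13}. For Theorem \ref{thm: main}(2) we move two coefficients together along a threshold, as in the double scaling of \cite{Liu21}. The details are in Sections 4 and 5.

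\section{Notation and conventions}
Our terminology follows \cite{KM98} and \cite{Kol13}. The boundary $\Delta$ of a Fano germ is a $\Qq$-divisor. Our bases are affine, so relatively ample divisors are ample.

\begin{defn}[Pairs]
A \emph{sub-pair} $(Y,B)$ is a normal variety with a divisor $B$, not necessarily effective, such that $K_Y+B$ is $\Rr$-Cartier. We write $A_{Y,B}$ for the log discrepancy, extended to real valuations as in \cite{JM12} by passing to a resolution. The sub-pair is \emph{sub-lc} if $A_{Y,B}\geq 0$. An \emph{lc place} is then a nontrivial valuation $v$ with a center on $Y$ and $A_{Y,B}(v)=0$. Its center is an \emph{lc center}.

An lc pair $(Y,B)$ is \emph{qdlt} if, near the generic point of each lc center, it is \'etale locally a simplicial toric variety with a reduced invariant divisor (cf. \cite[Section 5]{dFKX17}). Every dlt pair is qdlt.
\end{defn}

\begin{defn}[Koll\'ar models]
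Let $(X,\Delta)\to Z\ni z$ be a Fano germ. A \emph{model} is a normal variety $Y$, projective over $Z$, together with an isomorphism with $X$ over $Z\setminus\{z\}$. We let $\Delta_Y$ be the closure of the part of $\Delta$ over $Z\setminus\{z\}$, and $E_Y$ the sum of the prime divisors of $Y$ that map to $z$. We call $Y$ a \emph{Koll\'ar model} if
\begin{itemize}
\item $E_Y\neq 0$ and $(Y,\Delta_Y+E_Y)$ is qdlt, and
\item $-(K_Y+\Delta_Y+E_Y)$ is ample$/Z$.
\end{itemize}
Its \emph{rank} is the number of components of $E_Y$. In rank one the pair is plt, and $E_Y$ is called a \emph{Koll\'ar component}. A Koll\'ar model of rank two is a \emph{link}.

We write $\Sigma(Y)$ for the set of lc places of $(Y,\Delta_Y+E_Y)$ normalized by $v(\mathfrak m_z)=1$, with the topology of pointwise convergence.
\end{defn}

Suppose that $X=Z$ has dimension at least $2$, and let $E_Y=\sum E_i$. Then $\sum A_{X,\Delta}(E_i)E_i$ is effective, $\Qq$-Cartier and anti-ample$/X$. It therefore contains every curve over $z$, so $E_Y$ is the whole fiber. Thus our definition agrees with that of \cite{XZ25}.

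\begin{defn}[Normalized volume, \cite{Li18}]
Let $z\in(X,\Delta)$ be a klt singularity of dimension $n$. For a valuation $v$ centered at $z$, put
$$\vol(v):=\limsup_{m\to\infty}\frac{n!}{m^n}\dim\big(\Oo_{X,z}/\{\varphi\mid v(\varphi)\geq m\}\big).$$
For a divisor $G$ centered at $z$, put $\hvol(G):=A_{X,\Delta}(G)^n\vol(\ord_G)=\vol(v_G)$.
\end{defn}

\begin{defn}[Limits and special degenerations]
When $\dim Z=1$, a \emph{limit} of a Fano germ is the fiber over $z$ of a rank one Koll\'ar model whose fiber over $z$ is reduced. With the boundary given by adjunction, it is a klt log Fano pair.

Let $(\mathcal V,\Delta_{\mathcal V})\to\Aa^1$ be a flat projective $\Gm$-equivariant family such that $(\mathcal V,\Delta_{\mathcal V}+\mathcal V_0)$ is plt and $-(K_{\mathcal V}+\Delta_{\mathcal V})$ is ample. The fiber over $0$ is called a \emph{special degeneration} of the fiber over $1$.
\end{defn}

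\section{Preliminaries}

The first lemma is \cite[Proposition 3.10]{XZ25} in the case of singularities.

\begin{lem}\label{lem: simplex}
Let $Y$ be a Koll\'ar model with $E_Y=E_1+\dots+E_r$. Then
\begin{enumerate}
\item $(Y,\Delta_Y+E_Y)$ has a unique minimal lc center, namely $E_1\cap\dots\cap E_r$, and
\item the map $v\mapsto(v(E_1),\dots,v(E_r))$ identifies its lc places with $\Rr^r_{\geq 0}\setminus\{0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two facts on lc pairs with anti-ample log canonical divisor over an affine base. If $T$ is a reduced union of lc centers, then $H^1(Y,\mathcal I_T)=0$ \cite[Theorem 8.1]{Fuj11}. An intersection of lc centers is a union of lc centers \cite[Theorem 9.1]{Fuj11}.

By the first fact, $H^0(Z,\Oo_Z)=H^0(Y,\Oo_Y)$ surjects onto $H^0(T,\Oo_T)$. All lc centers lie over $z$, so $T$ is connected. Hence any two lc centers meet, and by the second fact one lc center $C$ is contained in all the others. The pair is simplicial toric near the generic point of $C$, and every $E_i$ passes through this point. So $C$ is a component of $\bigcap E_i$. Any other component would be an lc center and would contain $C$. This proves (1). A neighborhood of the generic point of $C$ meets every lc center, so the lc places are the toroidal valuations there. This proves (2).
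\end{proof}

\begin{lem}\label{lem: convex}
Let $Y_1,\dots,Y_k$ be Koll\'ar models of a Fano germ. Then $\bigcap_j\Sigma(Y_j)$ is empty or contractible.
\end{lem}

\begin{proof}
Put $Y:=Y_1$, and let $\sigma\cong\Rr^r_{\geq 0}$ be its cone of lc places. It is enough to show that, for any Koll\'ar model $Y'$, the lc places of $Y'$ that lie in $\sigma$ form a convex subcone.

Choose a general effective $D\sim_\Qq-(K_{Y'}+\Delta_{Y'}+E_{Y'})$ with small coefficients. By Bertini's theorem on a log resolution, $(Y',\Delta_{Y'}+E_{Y'}+D)$ is lc, and adding $D$ does not change the lc places. Since $Y$ and $Y'$ agree over $Z\setminus\{z\}$, the crepant sub-pair on $Y$ is $(Y,\Delta_Y+R+D_Y)$, where $D_Y\geq 0$ and $R$ is supported on $E_Y$. The variety $Y$ is $\Qq$-factorial at the generic point of its minimal lc center. For $v\in\sigma$ we get
$$0\leq A_{Y',\Delta_{Y'}+E_{Y'}+D}(v)=v(E_Y-R)-v(D_Y).$$
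On $\sigma$, the function $v(E_Y-R)$ is linear, and $v(D_Y)$ is a minimum of linear functions. So the difference is convex and non-negative, and its zero set is convex.
\end{proof}

The next proposition produces all of our models.

\begin{prop}\label{prop: compactification}
Assume that
\begin{itemize}
\item $V\to S$ is a projective morphism of normal varieties, with $S$ affine,
\item $(V,B)$ is a sub-lc sub-pair with rational coefficients, and $-(K_V+B)$ is ample,
\item $U\subset V$ is a dense open subset that meets every lc center of $(V,B)$,
\item $(U,B|_U)$ is log smooth and $B|_U\geq 0$, and
\item $H^0(U,\Oo_U)=H^0(S,\Oo_S)$.
\end{itemize}
Then there is a normal variety $Y$, projective over $S$ and containing $U$ as an open subset, with the following properties, where $B_Y$ is the closure of $B|_U$.
\begin{enumerate}
\item $Y\setminus U$ has codimension at least $2$, and $-(K_Y+B_Y)$ is ample. In particular, for $d$ sufficiently divisible,
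$$Y=\Proj\bigoplus_{m\geq 0}H^0\big(U,-md(K_U+B|_U)\big).$$
\item $(Y,B_Y)$ is dlt, and each of its lc centers meets $U$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1}. By blowing up outside $U$ we get a log resolution $g:W\to V$ which is an isomorphism over $U$, such that $N_0:=W\setminus U$ is a divisor and supports a $g$-ample divisor (cf. \cite[Theorem 10.45]{Kol13}). No lc center lies in $V\setminus U$, so the crepant pullback of $B$ has coefficients $<1$ along $N_0$. We subtract from it a small multiple of the $g$-ample divisor. Thus we may assume that $V=W$ is smooth, that $\Supp B\cup N_0$ is snc, that $B$ has coefficients $<1$ along $N_0$, and that $H:=-(K_W+B)$ is ample.\vspace{2mm}

\noindent\textbf{Step 2}. We contract $N_0$. Pick an effective $\Qq$-divisor $N$ with support $N_0$ such that $\Gamma:=B+N$ has coefficients in $[0,1)$ along $N_0$. For a rational $0<\epsilon\ll 1$, the divisor $H+\epsilon\lfloor\Gamma\rfloor$ is ample. Let $L$ be a general effective divisor $\Qq$-linearly equivalent to it, and put $\Theta:=\Gamma-\epsilon\lfloor\Gamma\rfloor+L$. Then $(W,\Theta)$ is klt, $\Theta$ is big, and $K_W+\Theta\sim_\Qq N$.

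By \cite[Corollaries 1.4.2 and 3.9.2]{BCHM10}, a $(K_W+\Theta)$-MMP$/S$ with scaling ends with a $\Qq$-factorial model $W'$ on which the transform $N'$ of $N$ is semi-ample. Every contracted curve lies in the transform of $N$. Hence $U$ remains an open subset of $W'$, disjoint from $N'$. It follows that $H^0(W',mN')=H^0(S,\Oo_S)$ for all $m\geq 0$. A semi-ample effective divisor with this property is zero. So every component of $N_0$ is contracted, $W'\setminus U$ has codimension at least $2$, and $K_{W'}+\Theta'\sim_\Qq 0$.\vspace{2mm}

\noindent\textbf{Step 3}. Let $D\sim_\Qq H$ be a general effective divisor with small coefficients, and let $D'$ be its transform on $W'$. For a rational $0<\eta\ll 1$, the pair $(W',\Theta'+\eta D')$ is klt, and its log canonical divisor is $\Qq$-linearly equivalent to the big divisor $\eta D'$. By \cite[Theorem 1.2]{BCHM10} it has a log canonical model $W'\dashrightarrow Y$ over $S$. This is a birational contraction, and the transform $D_Y$ of $D$ is ample.

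For divisible $m$, the map $U\dashrightarrow Y$ is given by $H^0(U,mH)$, which contains the very ample system $H^0(W,mH)$. So it is an injective birational morphism, hence an open immersion by Zariski's main theorem. Since $D_Y\sim_\Qq-(K_Y+B_Y)$, we get (1).

Finally, $K_W+B+D\sim_\Qq 0$, so $(W,B+D)$ and $(Y,B_Y+D_Y)$ have the same log discrepancies. Thus
$$A_{Y,B_Y}\geq A_{Y,B_Y+D_Y}=A_{W,B+D}\geq 0.$$
Every lc center of $(W,B+D)$ meets $U$, and $(Y,B_Y)$ is log smooth on $U$. This gives (2).
\end{proof}

\section{Koll\'ar models on a log resolution}

In this section we fix a Fano germ $(X,\Delta)\to Z\ni z$.

\begin{defn}
Let $Y_1,\dots,Y_k$ be Koll\'ar models, and let $\pi:W\to X$ be a projective resolution. Denote by $E_1,\dots,E_r$ the prime divisors of $W$ that map to $z$, by $F_1,\dots,F_s$ the remaining $\pi$-exceptional prime divisors, and by $\Delta_W$ the birational transform of the part of $\Delta$ over $Z\setminus\{z\}$. We say that $W$ is \emph{adapted} to $Y_1,\dots,Y_k$ if
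\begin{itemize}
\item $W$ dominates each of $Y_1,\dots,Y_k$,
\item $\mathfrak m_z\Oo_W=\Oo_W(-P)$ for a divisor $P=\sum p_iE_i$,
\item $\Delta_W+\sum E_i+\sum F_j$ has snc support, and
\item some divisor supported on $\sum E_i+\sum F_j$ is $\pi$-ample.
\end{itemize}
Note that every $p_i$ is positive and that $-P$ is nef$/Z$.
\end{defn}

Adapted resolutions exist. Let $X_1$ be the normalization of the main component of $X\times_Z\operatorname{Bl}_zZ\times_ZY_1\times_Z\dots\times_ZY_k$. On $X_1$, the pullback of each $-(K_{Y_j}+\Delta_{Y_j}+E_{Y_j})$ differs from the pullback of $-(K_X+\Delta)$ by a divisor over $z$. Hence some divisor over $z$ is ample$/X$. Now take a log resolution of $X_1$ that has a relatively ample exceptional divisor.

\begin{cons}\label{cons: complex}
Let $W$ be an adapted resolution. Consider the affine space of $\Rr$-divisors
$$B=\Delta_W+\sum_{i=1}^rb_iE_i+\sum_{j=1}^sc_jF_j,\qquad b_i,c_j\in\Rr.$$
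Let $\mathcal N$ (resp. $\mathcal A$) be the set of those $B$ for which every $c_j<1$ and $-(K_W+B)$ is nef$/Z$ (resp. ample$/Z$). These sets have the following properties.
\begin{itemize}
\item[(a)] Both are convex and $\mathcal A$ is open. If $B\in\mathcal N$, $B'\in\mathcal A$ and $0<\epsilon\leq 1$, then $(1-\epsilon)B+\epsilon B'\in\mathcal A$.
\item[(b)] Both are stable under adding a non-negative multiple of $P$.
\item[(c)] $\mathcal A$ contains a divisor with all $b_i<1$.
\end{itemize}
For (c), define $B_X$ by $K_W+B_X=\pi^*(K_X+\Delta)$, and subtract from $B_X$ a small multiple of a $\pi$-ample divisor supported on $\sum E_i+\sum F_j$.

We call $B\in\mathcal N$ a \emph{threshold divisor} if $\max_ib_i=1$, and then we put
$$I(B):=\{i\mid b_i=1\}.$$
If $W$ dominates a Koll\'ar model $Y$, then the crepant pullback of $\Delta_Y+E_Y$ is a threshold divisor. We define
$$\Kk:=\{I(B)\mid B\in\mathcal A\text{ is a threshold divisor}\}.$$
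Since $\mathcal A$ is open, every nonempty subset of a member of $\Kk$ is in $\Kk$. So $\Kk$ is a finite simplicial complex. For $J\subset\{1,\dots,r\}$, let $\Kk[J]$ be the subcomplex of simplices contained in $J$.
\end{cons}

\begin{prop}\label{prop: simplex to model}
Let $I\in\Kk$, and put $U_I:=W\setminus\big(\bigcup_{i\notin I}E_i\cup\bigcup_jF_j\big)$. Then
\begin{enumerate}
\item there is a dlt Koll\'ar model $Y_I$ that contains $U_I$ with complement of codimension at least $2$, so that $E_{Y_I}=\sum_{i\in I}E_i$, and
\item $\bigcap_{i\in I}E_i\subset W$ is nonempty and irreducible, and $\Sigma(Y_I)$ is the simplex of monomial valuations at its generic point.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a rational threshold divisor $B\in\mathcal A$ with $I(B)=I$. The lc centers of $(W,B)$ are the strata of $\sum_{i\in I}E_i$, and they all meet $U_I$.

A regular function on $U_I$ has no pole on $X$ over $Z\setminus\{z\}$, so it comes from a regular function on $Z\setminus\{z\}$. If $\dim Z\geq 2$, this function extends to $Z$ by normality. If $\dim Z=1$, it extends because it has no pole along $E_i$ for $i\in I$. So Proposition \ref{prop: compactification} applies to $(W,B)$ and $U_I$. Let $Y_I$ be the resulting variety.

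Over $Z\setminus\{z\}$, the pairs $(Y_I,\Delta_{Y_I})$ and $(X,\Delta)$ are isomorphic in codimension $1$, and both have anti-ample log canonical divisor. Hence they are isomorphic there, which proves (1). All lc centers of $Y_I$ meet $U_I$, so (2) follows from Lemma \ref{lem: simplex}.
\end{proof}

Let $\Dd$ be the dual complex of $\sum E_i$, regarded as a set of quasi-monomial valuations with $v(\mathfrak m_z)=1$. Let $\Dd[J]$ be the union of the cells whose vertices lie in $J$. By Proposition \ref{prop: simplex to model}, we may identify $\Kk$ with the subcomplex $\bigcup_{I\in\Kk}\Sigma(Y_I)$ of $\Dd$. Then $\Kk\cap\Dd[J]=\Kk[J]$.

\begin{thm}\label{thm: key}
Assume that
\begin{itemize}
\item either $J=\{1,\dots,r\}$, or
\item $J=I(B^*)$ for some threshold divisor $B^*\in\mathcal N$.
\end{itemize}
Then $\Kk[J]$ is nonempty and contractible.
\end{thm}

\begin{proof}
Put
$$\mathcal C:=\{B\in\mathcal A\mid b_i\leq 1\text{ for all }i\in J\},\qquad\mathcal C_i:=\{B\in\mathcal C\mid b_i=1\}\quad(i\in J).$$
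No bound is imposed on $b_i$ for $i\notin J$. By (a) and (c), $\mathcal C$ is convex and nonempty. The function
$$\tau_J(B):=\min_{i\in J}\frac{1-b_i}{p_i}$$
is continuous and non-negative on $\mathcal C$. By (b), the map $B\mapsto B+\tau_J(B)P$ sends $\mathcal C$ into $\bigcup_{i\in J}\mathcal C_i$, and it is the identity on this union. So the union is a retract of $\mathcal C$. Hence it is nonempty and contractible.

The union is an open subset of the boundary of a convex polyhedron, so it has a triangulation in which each $\mathcal C_i$ is a subcomplex. All intersections of the $\mathcal C_i$ are convex. By the nerve theorem \cite[Theorem 10.6]{Bjo95}, the nerve of $\{\mathcal C_i\}_{i\in J}$ is contractible.

It remains to show that this nerve is $\Kk[J]$. Clearly every simplex of $\Kk[J]$ belongs to it. Conversely, let $\emptyset\neq I\subset J$ and $B\in\bigcap_{i\in I}\mathcal C_i$. If $J=I(B^*)$, we replace $B$ with $(1-\epsilon)B^*+\epsilon B$ for $0<\epsilon\ll 1$. By (a), the new divisor still lies in $\bigcap_{i\in I}\mathcal C_i$, and it has $b_i<1$ for all $i\notin J$. If $J=\{1,\dots,r\}$, this step is not needed. Now decrease $b_i$ slightly for each $i\in J\setminus I$. The result is a threshold divisor $B\in\mathcal A$ with $I(B)=I$, so $I\in\Kk[J]$.
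\end{proof}

\begin{cor}\label{cor: path}
Assume that
\begin{itemize}
\item $B(t)$, $0\leq t\leq 1$, is a continuous path of threshold divisors in $\mathcal N$, and
\item $I(B(0))=\{a\}$ and $I(B(1))=\{a'\}$.
\end{itemize}
Then $E_a$ and $E_{a'}$ are joined by a finite sequence of dlt links, and each Koll\'ar component in this sequence has coefficient $1$ in some $B(t)$.
\end{cor}

\begin{proof}
By Theorem \ref{thm: key}, each $\Kk_t:=\Kk[I(B(t))]$ is nonempty and connected. For $t'$ near $t$ we have $I(B(t'))\subset I(B(t))$, so $\Kk_{t'}\subset\Kk_t$. Thus the connected component of $\bigcup_t\Kk_t$ that contains $\Kk_t$ is locally constant in $t$, hence constant. Since $\Kk_0=\{a\}$ and $\Kk_1=\{a'\}$, there is an edge path from $a$ to $a'$ in $\bigcup_t\Kk_t$. Apply Proposition \ref{prop: simplex to model} to its vertices and edges.
\end{proof}

\section{Proof of the main theorems}

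\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $Y$ and $Y'$ be the rank one Koll\'ar models of $E$ and $E'$. Let $W$ be adapted to both, and let $B^0$ and $B^1$ be the crepant pullbacks of $\Delta_Y+E$ and $\Delta_{Y'}+E'$. Both pairs are plt, so $E$ (resp. $E'$) is the only component of $B^0$ (resp. $B^1$) with coefficient $1$.

Put $B^t:=(1-t)B^0+tB^1$. Let $\tau$ be the function $\tau_J$ from the proof of Theorem \ref{thm: key}, with $J=\{1,\dots,r\}$. Then $\tau(B^t)\geq 0$, and $B^t+\tau(B^t)P$ is a continuous path of threshold divisors from $B^0$ to $B^1$. So (1) follows from Corollary \ref{cor: path}.

For (2) we use a different path. Assume that $X=Z$, and write $A:=A_{X,\Delta}$. The divisors
$$D_0:=B^0-B_X\quad\text{and}\quad D_1:=B^1-B_X$$
are the pullbacks of $A(E)E$ from $Y$ and of $A(E')E'$ from $Y'$. They are nonzero, effective, anti-nef$/X$, and supported over $z$. Put
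$$\mu(t):=\max_i\frac{\ord_{E_i}\big((1-t)D_0+tD_1\big)}{A(E_i)},\qquad l(t):=\frac{1-t}{\mu(t)},\qquad h(t):=\frac{t}{\mu(t)}.$$
Then $\mu$ is continuous and positive, and $\mu(0)=\mu(1)=1$. Hence
$$B(t):=B_X+l(t)D_0+h(t)D_1$$
is a continuous path of threshold divisors from $B^0$ to $B^1$. Taking $E_i=E$ and $E_i=E'$ in the definition of $\mu$ shows that $l(t)\leq 1$ and $h(t)\leq 1$.

Let $G$ be a member of the sequence that Corollary \ref{cor: path} gives for this path. For some $t$ we have
$$A(G)=l(t)\ord_GD_0+h(t)\ord_GD_1\leq\ord_GD_0+\ord_GD_1.$$
Put $\alpha:=\ord_GD_0/A(G)$ and $\alpha':=\ord_GD_1/A(G)$, so that $\alpha+\alpha'\geq 1$. Let $0\neq\varphi\in\Oo_{X,z}$. Near the fiber of $Y$ we have $\ddiv(\varphi)\geq v_E(\varphi)A(E)E$, and both sides are $\Qq$-Cartier. Pulling back to $W$ gives $v_G(\varphi)\geq\alpha v_E(\varphi)$. Similarly $v_G(\varphi)\geq\alpha'v_{E'}(\varphi)$. So we may take $\lambda:=\alpha/(\alpha+\alpha')$.

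These two inequalities between valuations imply that
$$\lambda\vol(v_G)^{1/n}\leq\vol(v_E)^{1/n}\quad\text{and}\quad(1-\lambda)\vol(v_G)^{1/n}\leq\vol(v_{E'})^{1/n}.$$
Adding them gives the bound on $\hvol(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: contractible}]
Let $W$ be adapted to $Y_1,\dots,Y_k$, and let $B_j$ be the crepant pullback of $\Delta_{Y_j}+E_{Y_j}$. Since $(W,B_j)$ is log smooth, $\Sigma(Y_j)=\Dd[I(B_j)]$.

Let $\emptyset\neq\Lambda\subset\{1,\dots,k\}$, and put $J:=\bigcap_{j\in\Lambda}I(B_j)$. Then $\bigcap_{j\in\Lambda}\Sigma(Y_j)=\Dd[J]$, and its intersection with $\Kk$ is $\Kk[J]$. If $J=\emptyset$, both are empty. Otherwise the average $B^*$ of the $B_j$ with $j\in\Lambda$ is a threshold divisor with $I(B^*)=J$. In this case $\Kk[J]$ is contractible by Theorem \ref{thm: key}, and $\Dd[J]$ is contractible by Lemma \ref{lem: convex}.

Put $\Sigma:=\bigcup_j\Sigma(Y_j)$. We have shown that the inclusion $\Sigma\cap\Kk\subset\Sigma$ restricts to a homotopy equivalence over every intersection of the subcomplexes $\Sigma(Y_j)$. By the gluing lemma for CW complexes and induction on $k$, it is a homotopy equivalence. So $\Sigma$ deformation retracts onto $\Sigma\cap\Kk$, and hence $\Sigma\cup\Kk$ deformation retracts onto $\Kk$. The latter is contractible by Theorem \ref{thm: key}. Thus it suffices to add the models $Y_I$ for $I\in\Kk$.
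\end{proof}

For Theorem \ref{thm: limits} we must turn a link into a pair of special degenerations. We do so with a family over the surface $s_1s_2=t$, which was used for K-semistable limits in \cite{ABHX20}.

\begin{prop}\label{prop: common degeneration}
Assume that
\begin{itemize}
\item $(X,\Delta)\to Z\ni z$ is a Fano germ, $\dim Z=1$, and $z=\ddiv(t)$,
\item $W$ is an adapted resolution whose fiber over $z$ is reduced, and
\item $\{1,2\}$ is an edge of $\Kk$.
\end{itemize}
Then the fibers of $Y_{\{1\}}$ and $Y_{\{2\}}$ over $z$ have a common special degeneration.
\end{prop}

\begin{proof}
Choose a rational threshold divisor $B\in\mathcal A$ with $I(B)=\{1,2\}$, and put $H:=-(K_W+B)$. Let
$$S:=\{s_1s_2=t\}\subset Z\times\Aa^2.$$
This is a smooth affine surface, on which $\Gm$ acts with weights $(1,-1)$.\vspace{2mm}

\noindent\textbf{Step 1}. We construct a sub-pair over $S$. Locally on $W$, write $t=xy$, where $x$ is an equation of $E_1$ and $y$ is an equation of $\sum_{i\neq 1}E_i$. Let $V$ be the blow-up of $W\times_ZS$ along the ideal $(s_1,x)$, and let $q:V\to W$ be the projection. Write $(s_1,x)\Oo_V=\Oo_V(-Q)$. Locally over $W$, the variety $V$ is covered by two hypersurfaces in $W\times\Aa^2$:
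\begin{align*}
&\{y=us_2\},&&\text{on which }s_1=ux,\\
&\{x=u's_1\},&&\text{on which }s_2=u'y,
\end{align*}
with $uu'=1$ on the overlap.

Let $\overline B:=\Supp\Delta_W+\sum E_i+\sum F_j$. Both charts are \'etale locally normal toric varieties on which $q^*\overline B$ is a reduced invariant divisor. If $\omega$ is a local generator of $\Oo_W(K_W)$, then $\omega\wedge ds_1/s_1$ generates $\Oo_V(K_V)$. Thus $K_V=q^*K_W$, and $(V,q^*B)$ is sub-lc because $B\leq\overline B$.

Let $T:=\ddiv(s_1)+q^*E_1-2Q$. This is the effective Cartier divisor given by $u=0$ in the first chart and by $u'=0$ in the second. Its complement is a $\Gm$-torsor over $W$. For a rational $0<\epsilon\ll 1$, put $B_V:=q^*B-\epsilon T$. Then $(V,B_V)$ is sub-lc, and
$$-(K_V+B_V)\sim_\Qq q^*(H+\epsilon E_1)-2\epsilon Q$$
is ample$/S$. No lc center of $(V,B_V)$ lies in $T$. So the lc centers are the closures of the preimages in $V\setminus T$ of $E_1$, $E_2$ and $E_1\cap E_2$. The last of these is irreducible by Proposition \ref{prop: simplex to model}.\vspace{2mm}

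\noindent\textbf{Step 2}. Let $U:=U_{\{1,2\}}$ and $\Uu:=q^{-1}(U)\setminus T$. Then $\Uu$ meets all three lc centers, and
$$B_V|_{\Uu}=q^*\Delta_W+\ddiv(s_1)+\ddiv(s_2)$$
is effective with snc support.

The ring $H^0(\Uu,\Oo_\Uu)$ is spanned by the functions $\varphi s_1^k$, where $k\in\mathbb Z$ and $\varphi$ is a rational function on $W$ with $\ddiv(\varphi)+kE_1\geq 0$ on $U$. Such a $\varphi$ is a regular function on $Z\setminus\{z\}$. The conditions along $E_1$ and $E_2$ say that $\ord_z\varphi\geq\max\{-k,0\}$. Hence $H^0(\Uu,\Oo_\Uu)=H^0(S,\Oo_S)$.

Proposition \ref{prop: compactification} now gives a projective morphism $\Xx\to S$ and a dlt pair $(\Xx,\Delta_\Xx+\Xx_1+\Xx_2)$ with anti-ample log canonical divisor, where $\Xx_i=\ddiv(s_i)$. Its lc centers are $\Xx_1$, $\Xx_2$ and the irreducible variety $\Xx_1\cap\Xx_2$. By the description of $\Xx$ as a $\Proj$, the action of $\Gm$ on $\Uu$ extends to $\Xx$.\vspace{2mm}

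\noindent\textbf{Step 3}. Over $\{s_2\neq 0\}\cong Z\times\Gm$, the variety $\Uu$ is $U_{\{1\}}\times\Gm$. So over this open set, $\Xx$ and $Y_{\{1\}}\times\Gm$ are isomorphic in codimension $1$. Both have anti-ample log canonical divisor, so they are isomorphic.

By adjunction for dlt pairs \cite[Theorems 4.16 and 4.19]{Kol13}, $\Xx_1$ is normal and carries a plt pair with anti-ample log canonical divisor, whose reduced boundary is $\Xx_1\cap\Xx_2$. This divisor is the fiber over $0$ of the flat equivariant morphism $s_2:\Xx_1\to\Aa^1$. The fiber over $1$ is the fiber of $Y_{\{1\}}$ over $z$. So $\Xx_1\cap\Xx_2$, with the boundary given by adjunction from $\Xx$, is a special degeneration of that fiber. The same argument applies to $\Xx_2$ and $Y_{\{2\}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: limits}]
We may shrink $Z$ around $z$. By inversion of adjunction, $X$ and $X'$ are rank one Koll\'ar models of the germ $(X,\Delta)\to Z\ni z$. This remains true, with the same fibers, after a base change that extracts a root of a local parameter at $z$.

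Take a resolution adapted to $X$ and $X'$. By semistable reduction \cite{KKMS73} (see also \cite[Theorem 7.17]{KM98}), we can make its fiber over $z$ reduced by such a base change, followed by normalization and a projective toroidal modification of the fiber. The other components of the snc divisor are transversal to the strata of the fiber, so the total divisor stays snc. The toroidal modification has a relatively ample divisor supported in the fiber, so the new resolution $W$ is again adapted.

The proof of Theorem \ref{thm: main}(1), applied to $W$, gives an edge path in $\Kk$ from $X_z$ to $X'_z$. Each vertex $i$ of this path gives a rank one Koll\'ar model $Y_{\{i\}}$ with reduced fiber, and hence a limit of the family. By Proposition \ref{prop: common degeneration}, consecutive limits have a common special degeneration.
\end{proof}

\end{document}
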